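\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mm}{\mathcal{M}^{-}}
\newcommand{\Mp}{\mathcal{M}^{+}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Nondivergence equations on K\"ahler manifolds]{Harnack inequality for nondivergence equations on K\"ahler manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly elliptic equations in the complex Hessian, with measurable coefficients, on complete K\"ahler manifolds of nonnegative Ricci curvature. For every ellipticity ratio we obtain a scale-invariant Harnack inequality, H\"older estimates and a Liouville theorem. This solves the K\"ahler case of a problem raised by Ni \cite{Ni}, who proved the inequality for the same operators under nonnegative bisectional curvature. The curvature enters only through volume doubling and the Poincar\'e inequality.

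\bigskip

\noindent{\sc Mathematics Subject Classification 2020}: 35B65, 58J05, 32W20, 53C55
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Harnack inequality for equations of the form
\begin{equation}\label{eq:L}
Lu:=\sum_{j,k=1}^n a^{j\bar k}(x)\,\frac{\partial^2u}{\partial z^j\partial\bar z^k}=f
\end{equation}
on a complete connected K\"ahler manifold $(M,\omega)$ of complex dimension $n$. Here $\omega=i\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$, and the Hermitian tensor $a^{j\bar k}$ is only assumed to be measurable and to satisfy
\begin{equation}\label{eq:ell}
\lambda\,(g^{j\bar k})\le (a^{j\bar k})\le\Lambda\,(g^{j\bar k})
\end{equation}
for some $0<\lambda\le\Lambda$. Our main result (Theorem \ref{thm:ricci}) is that, if $\Ric\ge0$ and $p>n$, every nonnegative solution in a geodesic ball $B_{2R}$ satisfies
\begin{equation}\label{eq:main}
\sup_{B_R}u\le C\Big\{\inf_{B_R}u+R^2\Big(\fint_{B_{2R}}|f|^p\Big)^{1/p}\Big\},\qquad C=C(n,p,\lambda,\Lambda).
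\end{equation}

Operators like \eqref{eq:L} arise whenever a fully nonlinear equation in the complex Hessian is linearised. They also include the Chern Laplacians of the Hermitian metrics uniformly equivalent to $\omega$. In a coordinate chart they are covered by the theorem of Krylov and Safonov \cite{KS}, but the constant then depends on the chart. That gives no information on large balls, or along a degenerating family of metrics.

For the Laplacian, the Harnack inequality under $\Ric\ge0$ goes back to Yau \cite{Y1}. Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC1} extended it to uniformly elliptic operators in divergence form, assuming only volume doubling and the Poincar\'e inequality. The nondivergence theory was started by Cabr\'e \cite{Ca}, on manifolds of nonnegative \emph{sectional} curvature. Kim \cite{Ki} replaced this hypothesis by upper bounds for $\Delta d$ and $Ld$, where $d$ is the distance from an arbitrary point. Wang and Zhang \cite{WZ} treated negative lower curvature bounds and weighted Laplacians. For a general operator, these results require more information on the Hessian of $d$ than a bound on its trace.

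The closest result to ours is due to Ni \cite[Theorem 1.5]{Ni}. He proved \eqref{eq:main}, with $p=2n$, for the operators \eqref{eq:L}--\eqref{eq:ell} on complete K\"ahler manifolds of nonnegative holomorphic \emph{bisectional} curvature. Right after the proof he posed the problem of obtaining a similar result under nonnegative Ricci curvature. We solve this problem in the setting of his theorem. It can also be read as a question about Riemannian manifolds and operators acting on the full real Hessian, and we make no claim in that generality.

The proofs in \cite{Ca,Ki,Ni,WZ} rest on a version of the Aleksandrov--Bakelman--Pucci (ABP) estimate. A supersolution is touched from below by the functions $c-d(\cdot,y)^2$, and the measure of the contact set is bounded from below by the area formula. A barrier built from $d$ then carries information from one ball to another. Both steps need an upper bound for $L(d^2)$, which the Laplacian comparison theorem does not provide. We never differentiate the distance twice, and this forces three changes.

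\begin{enumerate}
\medskip
\item \textit{The contact set.} We touch $\min\{u,1\}$ from below by its envelope $\psi$ among the functions satisfying $\theta:=\omega+K^{-1}i\partial\bar\partial\psi\ge0$. The number $K$ plays the role of the opening of a paraboloid. The measure $\theta^n$ is carried by the contact set, where the equation bounds its density. In place of the area formula we use the identity
$$
\theta^n-\omega^n=K^{-1}\,i\partial\bar\partial\psi\wedge S,\qquad S=\sum_{j=0}^{n-1}\theta^j\wedge\omega^{n-1-j},
$$
familiar from Yau's uniform estimate for the Monge--Amp\`ere equation \cite{Y2}. Since $S$ is closed and $S\ge\omega^{n-1}$, the envelope solves an equation in divergence form, although $u$ does not. Plurisubharmonic envelopes have been used for ABP type estimates in $\mathbb C^n$ in \cite{DD}, and for uniform estimates on compact manifolds in \cite{GL}.

\medskip
\item \textit{From measure to pointwise bounds.} We control $S$ from above only in mass, so De Giorgi's iteration cannot be applied directly to $\psi$. We show instead that $u$ satisfies a Caccioppoli--Sobolev inequality up to an error that is small when $K$ is large. We then iterate on $u$, with a new envelope and a new opening at each step.

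\medskip
\item \textit{The absence of a barrier.} The sets $\{i\partial\bar\partial u\ge-t\omega\}$ increase with $t$, so there is a long range of values of $t$ over which their measure hardly changes. At the end of such a range, $\theta^n\le\omega^n$ up to a small error, and Moser's logarithmic estimate \cite{Mos} applies to $\psi$. The comparison of contact sets of different openings comes from the Euclidean arguments of Savin \cite{Sa} and Mooney \cite{Moo}; the latter also avoids barriers.
\end{enumerate}

\medskip

\noindent Together these steps give a growth lemma for sets of arbitrary density. The Harnack inequality follows from it by covering arguments of the kind found in \cite{KS,CC,WZ}.

The only geometric inputs, apart from $d\omega=0$, are volume doubling and the Poincar\'e inequality. Thus, on K\"ahler manifolds, the hypotheses of the divergence form theory suffice for \eqref{eq:L} as well (Theorem \ref{thm:harnack}). The constants do not deteriorate under collapsing. They are the same for all complete Ricci-flat K\"ahler manifolds of a given dimension, among which only the flat ones meet the curvature assumptions of \cite{Ca} or \cite{Ni}. The range $p>n$ is optimal for $n\ge2$. In $\mathbb C^n$ it is the range given by Ko\l odziej's estimate \cite{Ko}; see also \cite{Li}. Recent H\"older estimates for the linearised complex Monge--Amp\`ere equation, such as those of \cite{TZ}, concern a different situation: the operator there is the Laplacian of a K\"ahler metric, and the constants depend on a fixed compact background.

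Section \ref{sec:prelim} contains the definitions and the results that we quote. The envelope is studied in Section \ref{sec:env}. Section \ref{sec:measure} contains the two estimates in measure that form the core of the argument. In Section \ref{sec:harnack} we derive the Harnack inequality, the H\"older estimate and the Liouville theorem.

\section{Extremal operators and plurisubharmonic functions}\label{sec:prelim}

We set $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. We write $\mu$ for the measure $\omega^n$, a constant multiple of the Riemannian volume. For a real function $v$,
\begin{equation}\label{eq:grad}
0\le dv\wedge d^cv\le\tfrac12|\nabla v|^2\omega,\qquad dv\wedge d^cv\wedge\omega^{n-1}=\tfrac1{2n}|\nabla v|^2\omega^n .
\end{equation}
Let $e_1,\dots,e_n$ be the eigenvalues of $dd^cu$ with respect to $\omega$. The extremal operators are
$$
\Mm u:=\sum_{j=1}^n\big(\lambda e_j^+-\Lambda e_j^-\big),\qquad \Mp u:=-\Mm(-u).
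$$
If $u$ solves \eqref{eq:L}--\eqref{eq:ell}, then $\Mm u\le|f|$ and $\Mp u\ge-|f|$. We work with these two inequalities, so the results apply equally to Bellman and Isaacs equations built from such operators. From now on $f\ge0$, unless stated otherwise.

If $B=B_r(x)$ is an open geodesic ball, $tB$ denotes $B_{tr}(x)$, and $v_B=\fint_Bv\,d\mu$ is the mean of $v$ over $B$.

\begin{definition}\label{def:H}
Let $D\ge1$, $\nu>2$ and $0<R_0\le\infty$. We say that $M$ satisfies $(H)$ if, for every ball $B=B_r(x)$ with $r\le R_0$,
\begin{equation}\label{eq:V}
\mu(B_r(x))\le D\,(r/s)^\nu\mu(B_s(x))\qquad\text{for all } 0<s\le r,
\end{equation}
and
\begin{equation}\label{eq:P}
\int_B|v-v_B|^2d\mu\le Dr^2\int_B|\nabla v|^2d\mu
\end{equation}
for every $v$ of class $W^{1,2}$ in a neighbourhood of $\overline B$.
\end{definition}

\begin{remark}\label{rem:ricci}
If $\Ric\ge-\kappa$ with $\kappa\ge0$, then $(H)$ holds for every $\nu>2n$ and every finite $R_0$, with $D=D(n,\kappa R_0^2)$. This follows from the Bishop--Gromov theorem and Buser's inequality; see \cite{Bu} and \cite[Section 5.6]{SC2}. If $\kappa=0$ one can take $R_0=\infty$.
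\end{remark}

We assume $(H)$ throughout and fix
$$
\nu/2<p<\infty .
$$
Letting $s\to0$ in \eqref{eq:V} shows that $\nu\ge2n$, so $p>n$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,p,\nu$ and $D$. The letters $C$ and $c$ denote positive universal constants.

It is known that $(H)$ implies a Sobolev inequality (\cite[Theorem 5.1]{HK}; see also \cite{SC1}). Namely, put $q=\nu/(\nu-2)$. If $B$ has radius $r\le R_0/100$ and $v\in W^{1,2}$ has compact support in $B$, then
\begin{equation}\label{eq:S}
\Big(\fint_B|v|^{2q}d\mu\Big)^{1/q}\le C\fint_B\big(r^2|\nabla v|^2+v^2\big)d\mu .
\end{equation}

For a ball $B$ of radius $r$ we write
$$
\|f\|_B:=r^2\Big(\fint_B|f|^pd\mu\Big)^{1/p}.
$$
Suppose $B'=B_s(y)\subset B$ and $s\le r\le R_0/2$. Since $B\subset B_{2r}(y)$, \eqref{eq:V} gives
\begin{equation}\label{eq:mono}
\mu(B')\ge c\,(s/r)^\nu\mu(B),\qquad \|f\|_{B'}\le C_1(s/r)^{2-\nu/p}\|f\|_B\le C_1\|f\|_B ,
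\end{equation}
with a universal constant $C_1\ge3$.

\begin{remark}\label{rem:scale}
Replacing $\omega$ by $r^{-2}\omega$ and $f$ by $r^2f$ turns a ball of radius $r$ into a unit ball. It preserves the differential inequalities, the quantity $\|f\|_B$ and the constants $D,\nu$. We may also divide all the measures in a given argument by one positive number, so that a chosen ball has $\mu$-measure one.
\end{remark}

We now recall what we need from pluripotential theory; see \cite{BT1,BT2} and \cite[Chapters 3--5]{GZ}. All the statements are local. Let $\Omega\subset M$ be open and $K>0$. A function $\psi$ on $\Omega$ is \emph{$K\omega$-plurisubharmonic} ($K\omega$-psh) if $\psi+K\rho$ is plurisubharmonic whenever $\rho$ is a local potential of $\omega$, that is, $dd^c\rho=\omega$. When $\psi$ is bounded, we set
\begin{equation}\label{eq:notation}
\theta=\omega+K^{-1}dd^c\psi,\qquad T_j=\theta^j\wedge\omega^{n-1-j},\qquad S=\sum_{j=0}^{n-1}T_j .
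\end{equation}
The products are those of Bedford and Taylor. They are closed positive currents, and
\begin{equation}\label{eq:tele}
K^{-1}dd^c\psi\wedge T_j=\theta^{j+1}\wedge\omega^{n-j-1}-\theta^j\wedge\omega^{n-j},\qquad 0\le j\le n-1.
\end{equation}

\begin{lemma}[Integration by parts]\label{lem:ibp}
A bounded $K\omega$-psh function $\psi$ belongs to $W^{1,2}_{\rm loc}(\Omega)$ and satisfies the identity in \eqref{eq:grad}. The products $d\psi\wedge d^c\psi\wedge T_j$ are positive Radon measures. For smooth $\phi$, the mixed products $d\phi\wedge d^c\psi\wedge T_j$ satisfy the Cauchy--Schwarz inequality. If $\phi\in C_c^\infty(\Omega)$ and $\chi$ is smooth on a closed interval containing the range of $\psi$, then
$$
\int\phi\,\chi(\psi)\,dd^c\psi\wedge T_j=-\int\phi\,\chi'(\psi)\,d\psi\wedge d^c\psi\wedge T_j-\int\chi(\psi)\,d\phi\wedge d^c\psi\wedge T_j .
$$
\end{lemma}

For smooth $\psi$ the last formula is Stokes' theorem. The general case follows by a partition of unity, local decreasing regularisation and the convergence theorems of \cite{BT1,BT2}.

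\begin{lemma}[Balayage, {\cite[Proposition 9.1]{BT1}}]\label{lem:bal}
Let $\varphi$ be bounded and plurisubharmonic in an open set $U'\subset\mathbb C^n$, and let $U\Subset U'$ be a Euclidean ball. There is a bounded plurisubharmonic function $\tilde\varphi\ge\varphi$ in $U'$ such that $\tilde\varphi=\varphi$ in $U'\setminus U$ and $(dd^c\tilde\varphi)^n=0$ in $U$.
\end{lemma}

The last tool is a special case of Demailly's inequality for the Monge--Amp\`ere measure of a maximum; see \cite[Chapter 3]{GZ}.

\begin{lemma}\label{lem:dem}
If $\varphi_1\le\varphi_2$ are bounded plurisubharmonic functions, then $(dd^c\varphi_1)^n\le(dd^c\varphi_2)^n$ as measures on the set $\{\varphi_1=\varphi_2\}$.
\end{lemma}

\section{The envelope and its Monge--Amp\`ere measure}\label{sec:env}

Let $\Omega\subset M$ be open, let $u\in C^2(\Omega)$ be nonnegative and let $K>0$. The \emph{envelope of $u$ in $\Omega$ with opening $K$} is
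$$
\psi:=\sup\big\{\varphi:\ \varphi\text{ is $K\omega$-psh in }\Omega,\ \varphi\le\min\{u,1\}\big\}.
$$
No boundary condition is imposed, and no convexity of $\Omega$ is needed. We use the notation \eqref{eq:notation} and define the contact set
$$
\Gamma:=\{x\in\Omega:\ \psi(x)=u(x)<1\}.
$$
The next lemma is a local form of well-known properties of envelopes (compare \cite{GL}).

\begin{lemma}\label{lem:env}
The envelope is $K\omega$-psh and $0\le\psi\le\min\{u,1\}$. Moreover $\theta^n=F\omega^n$, for a Borel function $F\ge0$ such that:
\begin{enumerate}
\item $F=0$ on $\{\psi<\min\{u,1\}\}$ and $F\le1$ on $\{\psi=1\}$;
\item on $\Gamma$ we have $dd^cu\ge-K\omega$ and $F\le\prod_{j=1}^n(1+e_j/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bar u=\min\{u,1\}$. The zero function is a competitor, so $0\le\psi\le\bar u$. The upper semicontinuous regularisation of $\psi$ is $K\omega$-psh, and it lies below $\bar u$ because $\bar u$ is continuous. Hence it equals $\psi$.

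Suppose $\psi(x)<\bar u(x)$, and let $\rho$ be a potential of $\omega$ near $x$. By semicontinuity, there are coordinate balls $U\Subset U'\Subset\Omega$ centred at $x$ such that
$$
\sup_{U'}(\psi+K\rho)<\inf_{U'}(\bar u+K\rho).
$$
Apply Lemma \ref{lem:bal} to $\varphi=\psi+K\rho$. By the maximum principle, $\tilde\varphi\le\sup_{U'}\varphi<\bar u+K\rho$ in $U'$. So the function equal to $\tilde\varphi-K\rho$ in $U'$ and to $\psi$ elsewhere is a competitor. It is at least $\psi$, hence equal to $\psi$, and therefore $\theta^n=0$ in $U$.

Next let $h$ be either $u$ or the constant $1$, so that $h\in C^2$ and $\psi\le h$. Suppose $\psi(x)=h(x)$. Then $h+K\rho$ satisfies the sub-mean value inequality on small complex discs centred at $x$, because $\psi+K\rho$ does. Thus $K\omega+dd^ch\ge0$ at $x$. Given $K'>K$, both $\psi$ and $h$ are therefore $K'\omega$-psh near $x$. Lemma \ref{lem:dem} gives
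$$
(K\omega+dd^c\psi)^n\le(K'\omega+dd^c\psi)^n\le(K'\omega+dd^ch)^n\qquad\text{on }\{\psi=h\}.
$$
Now let $K'\downarrow K$. The lemma follows, since the sets $\{\psi<\bar u\}$, $\{\psi=1\}$ and $\Gamma$ form a partition of $\Omega$.
\end{proof}

The next corollary is the only place where we exploit uniform ellipticity.

\begin{corollary}\label{cor:ell}
Suppose in addition that $\Mm u\le f$ in $\Omega$, and let $0<\tau\le1$. Then
\begin{equation}\label{eq:F1}
F\le1+C\big(\tau+f/K+(f/K)^n\big)\qquad\text{on }\Gamma\cap\{dd^cu\ge-\tau K\omega\}.
\end{equation}
In particular,
\begin{equation}\label{eq:F2}
F\le C\big(1+(f/K)^p\big)\qquad\text{on }\Gamma .
\end{equation}
\end{corollary}

\begin{proof}
At a point of the set in \eqref{eq:F1} we have $\lambda\sum e_j^+\le f+n\Lambda\tau K$. Each factor $1+e_j/K$ thus lies in $[0,1+a]$, where $a=(f/K+n\Lambda\tau)/\lambda$. Since $(1+a)^n\le1+C(a+a^n)$, we obtain \eqref{eq:F1}. Taking $\tau=1$ and using $p>n$ gives \eqref{eq:F2}.
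\end{proof}

We turn to integral estimates. Given concentric balls $B_r\subset B_{r+s}$, a \emph{cutoff} for the pair is a function $\eta\in C_c^\infty(B_{r+s})$ with $0\le\eta\le1$, $\eta=1$ on $B_r$ and $|\nabla\eta|^2\le2s^{-2}$. Cutoffs are obtained by smoothing a Lipschitz function of the distance. By \eqref{eq:grad} they satisfy $d\eta\wedge d^c\eta\le s^{-2}\omega$.

\begin{lemma}\label{lem:energy}
Let $\psi$ be $K\omega$-psh in $B_{r+s}$, with $0\le\psi\le1$, and let $\eta$ be a cutoff for $B_r\subset B_{r+s}$. If $\chi$ is smooth on $[0,1]$ and $\chi'<0$, then, for $0\le j\le n-1$,
\begin{multline*}
\int\eta^2\chi(\psi)\,dd^c\psi\wedge T_j\\
\ge\frac12\int\eta^2|\chi'(\psi)|\,d\psi\wedge d^c\psi\wedge T_j-\frac2{s^2}\int_{B_{r+s}}\frac{\chi(\psi)^2}{|\chi'(\psi)|}\,\omega\wedge T_j .
\end{multline*}
\end{lemma}

\begin{proof}
Take $\phi=\eta^2$ in Lemma \ref{lem:ibp}. By the Cauchy--Schwarz inequality, the mixed term $2\int\eta\chi(\psi)\,d\eta\wedge d^c\psi\wedge T_j$ is bounded in absolute value by
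\[
\frac12\int\eta^2|\chi'(\psi)|\,d\psi\wedge d^c\psi\wedge T_j+2\int\frac{\chi(\psi)^2}{|\chi'(\psi)|}\,d\eta\wedge d^c\eta\wedge T_j .\qedhere
\]
\end{proof}

A first consequence is an inequality of Chern--Levine--Nirenberg type whose constant is independent of the geometry.

\begin{corollary}\label{cor:mass}
If $\psi$ is $K\omega$-psh in $B_{r+ns}$ and $0\le\psi\le1$, then
$$
\int_{B_r}\omega\wedge S\le\Big(2+\frac8{Ks^2}\Big)^n\mu(B_{r+ns}).
$$
\end{corollary}

\begin{proof}
Let $b=2+8/(Ks^2)$, $0\le j\le n-2$ and $0<t\le r+(n-2)s$. Let $\eta$ be a cutoff for $B_t\subset B_{t+s}$. Lemma \ref{lem:energy} with $\chi(\psi)=-1-\psi$ gives
$$
\int_{B_t}\omega\wedge T_{j+1}=\int_{B_t}\theta\wedge T_j\le\int\eta^2(1+\psi)\,\theta\wedge T_j\le b\int_{B_{t+s}}\omega\wedge T_j .
$$
By induction, $\int_{B_r}\omega\wedge T_j\le b^j\mu(B_{r+js})$ for $j\le n-1$. Finally, $\sum_{j<n}b^j\le b^n$.
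\end{proof}

\section{Two estimates in measure}\label{sec:measure}

From here until the end of Lemma \ref{lem:max}, sub- and supersolutions are of class $C^2$ and $f$ is continuous. The ball on which the differential inequality is assumed has radius at most $R_0/100$.

We begin with a Caccioppoli--Sobolev inequality for $u$ in which the opening is a free parameter. It is stated in the normalisation of Remark \ref{rem:scale}.

\begin{lemma}\label{lem:cacc}
There is a universal $C_0\ge1$ with the following property. Let $u\ge0$ and $\Mm u\le f$ in $B_2$, where $\mu(B_2)=1$ and $\int_{B_2}f^pd\mu\le1$. If $1\le r<r+\ell\le2$ and $K\ge C_0\ell^{-2}$, then
$$
\Big(\int_{B_r}(1-u)_+^{2q}\,d\mu\Big)^{1/q}\le CK\Big[\mu\big(\{u<1\}\cap B_{r+\ell}\big)+(K\ell^2)^{-p}\Big].
$$
\end{lemma}

\begin{proof}
Denote the expression in square brackets by $Z$. Let $N=\lceil p\rceil$ and $C_0=4n(N+n+1)^2$, and put
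$$
s=\frac{\ell}{N+n+1},\qquad r_i=r+is,\qquad\sigma=\frac1{Ks^2}\le\frac1{4n}.
$$
Let $\psi$ be the envelope of $u$ in $B_2$ with opening $K$, and let $w=1-\psi$. Then $(1-u)_+\le w\le1$. By Lemma \ref{lem:env}, $wF$ vanishes outside $\Gamma$, and $\Gamma\subset\{u<1\}$. Since $\ell\le1$, \eqref{eq:F2} gives
\begin{equation}\label{eq:wF}
\int_{B_{r+\ell}}w\,\theta^n\le C\Big[\mu\big(\{u<1\}\cap B_{r+\ell}\big)+K^{-p}\Big]\le CZ .
\end{equation}

We want a similar bound for the mixed measures. For $0\le i\le N+1$, set
$$
X_i=\int_{B_{r_i}}w\,\omega\wedge S .
$$
Since $r_{N+1}+ns=r+\ell\le2$, Corollary \ref{cor:mass} shows that $X_i\le X_{N+1}\le10^n$. Fix $0\le i\le N$ and a cutoff $\eta$ for $B_{r_i}\subset B_{r_{i+1}}$, and write
$$
a_j=\int\eta^2w\,\theta^j\wedge\omega^{n-j},\qquad 0\le j\le n.
$$
Apply Lemma \ref{lem:energy} with $\chi(\psi)=1-\psi$. Using \eqref{eq:tele} and $w^2\le w$, we get
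$$
a_{j+1}-a_j\ge\frac1{2K}\int\eta^2\,d\psi\wedge d^c\psi\wedge T_j-2\sigma\int_{B_{r_{i+1}}}w\,\omega\wedge T_j .
$$
We add these inequalities from a given index $j$ up to $n-1$, and bound $a_n$ by \eqref{eq:wF}. The result is
\begin{equation}\label{eq:aj}
a_j+\frac1{2K}\int\eta^2\,d\psi\wedge d^c\psi\wedge T_j\le CZ+2\sigma X_{i+1},\qquad 0\le j\le n-1 .
\end{equation}
As $X_i\le a_0+\dots+a_{n-1}$, it follows that $X_i\le CZ+2n\sigma X_{i+1}$. We iterate this for $i=1,\dots,N$. Since $2n\sigma\le\frac12$, $N\ge p$ and $\sigma=(N+n+1)^2(K\ell^2)^{-1}$, we obtain
\begin{equation}\label{eq:X1}
X_1\le CZ+(2n\sigma)^N10^n\le CZ .
\end{equation}

Now take $i=j=0$ in \eqref{eq:aj}. Together with \eqref{eq:grad} and \eqref{eq:X1}, it gives
$$
\int\eta^2|\nabla w|^2d\mu\le CKZ .
$$
Moreover, since $w^2\le w$, $\omega^n\le\omega\wedge S$ and $1\le s^{-2}\le K$,
$$
\int w^2\big(|\nabla\eta|^2+\eta^2\big)d\mu\le3s^{-2}X_1\le CKZ .
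$$
The lemma follows from \eqref{eq:S} applied to $\eta w$ in $B_2$, because $\eta w\ge(1-u)_+$ in $B_r$.
\end{proof}

\begin{theorem}[Critical density]\label{thm:density}
There is a universal $\delta_0\in(0,1)$ such that the following holds. Let $u\ge0$ and $\Mm u\le f$ in $2B$, and let $t>0$. If
$$
\|f\|_{2B}\le t\qquad\text{and}\qquad\mu\big(\{u<t\}\cap2B\big)\le\delta_0\,\mu(2B),
$$
then $u\ge t/2$ in $B$.
\end{theorem}

\begin{proof}
We may assume that $t=1$, $B=B_1$ and $\mu(B_2)=1$. Then $\|f\|_{L^p(B_2)}\le\frac14$. For $i\ge0$, set
$$
k_i=\tfrac12+2^{-i-1},\qquad r_i=1+2^{-i},\qquad Y_i=\mu\big(\{u<k_i\}\cap B_{r_i}\big)\le1 .
$$
The sequence $Y_i$ is nonincreasing. It suffices to prove that it tends to zero, since then the open set $\{u<\frac12\}\cap B_1$ has measure zero and is empty. So we may suppose that $Y_i>0$ for all $i$.

Apply Lemma \ref{lem:cacc} to $u/k_i$, whose right-hand side is $f/k_i\le2f$, with
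$$
r=r_{i+1},\qquad\ell=2^{-i-1},\qquad K=C_0\,\ell^{-2}\,Y_i^{-1/p}.
$$
With this choice, $(K\ell^2)^{-p}\le Y_i$. On $\{u<k_{i+1}\}$ we have $1-u/k_i\ge2^{-i-2}$. Hence $4^{-i-2}Y_{i+1}^{1/q}\le C4^iY_i^{1-1/p}$, that is,
$$
Y_{i+1}\le C\,b^i\,Y_i^{1+\gamma},\qquad b=16^q,\qquad1+\gamma=\frac{1-1/p}{1-2/\nu}.
$$
The assumption $p>\nu/2$ says exactly that $\gamma>0$. If $C\delta_0^\gamma\le b^{-1/\gamma}$, induction gives $Y_i\le b^{-i/\gamma}\delta_0$, which tends to zero.
\end{proof}

The second estimate does the work usually assigned to a barrier. It says that a supersolution which is bounded on a small portion of a ball is bounded, by a larger constant, on almost all of it.

\begin{theorem}[Expansion in measure]\label{thm:expansion}
Given $\delta_1,\delta_2\in(0,1)$, there is $H_0>1$, depending only on $\delta_1,\delta_2$ and universal constants, such that the following holds. If $u\ge0$ and $\Mm u\le f$ in $3B$, and
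$$
\|f\|_{3B}\le1,\qquad\mu\big(\{u\le1\}\cap B\big)\ge\delta_1\,\mu(B),
$$
then $\mu\big(\{u>H_0\}\cap B\big)\le\delta_2\,\mu(B)$.
\end{theorem}

\begin{proof}
We may assume that $B=B_1$ and $\mu(B_1)=1$. Then $\mu(B_3)\le C$ and, since $p>n$, $\int_{B_3}(f+f^n)\,d\mu\le C$. Let $J\ge5$ be an integer, to be chosen at the end, and let $k=1/J$. The constants $C$ below do not depend on $J$.

The sets
$$
G_m=\{x\in B_3:\ dd^cu(x)\ge-J^m\omega\},\qquad m=0,1,\dots,J,
$$
increase with $m$. So there is $m\in\{0,\dots,J-1\}$ with
$$
\mu(G_{m+1}\setminus G_m)\le\mu(B_3)/J\le Ck .
$$
Put $t=J^{m+1}$, so that $J\le t\le J^J$. Let $\psi$ be the envelope of $u/t$ in $B_3$ with opening $1$. By Lemma \ref{lem:env}, $\Gamma\subset G_{m+1}$ and $F\le1$ outside $\Gamma$. We apply \eqref{eq:F1} to $u/t$, with $\tau=k$ on $\Gamma\cap G_m$ and with $\tau=1$ on $\Gamma\setminus G_m$. This gives
\begin{equation}\label{eq:excess}
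\int_{B_3}(F-1)_+\,d\mu\le Ck+C\mu(G_{m+1}\setminus G_m)+\frac Ct\int_{B_3}(f+f^n)\,d\mu\le Ck .
\end{equation}

Let $h=\log(\psi+k)$ and let $\eta$ be a cutoff for $B_1\subset B_2$. We apply Lemma \ref{lem:energy} with $\chi(\psi)=1/(\psi+k)$, for which $\chi^2/|\chi'|=1$, and sum over $j$. By \eqref{eq:tele} and \eqref{eq:grad},
$$
\int\eta^2\,\frac{F-1}{\psi+k}\,d\mu\ge\frac1{4n}\int\eta^2|\nabla h|^2d\mu-2\int_{B_2}\omega\wedge S .
$$
The last integral is at most $C$, by Corollary \ref{cor:mass} with $r=2$ and $s=1/n$. Since $\psi+k\ge k$, we deduce from \eqref{eq:excess} that
\begin{equation}\label{eq:log}
\int_{B_1}|\nabla h|^2d\mu+\int_{B_1}\frac{(1-F)_+}{\psi+k}\,d\mu\le C .
\end{equation}

The first term in \eqref{eq:log} shows that $\psi$ is small on most of $B_1$. Indeed, by \eqref{eq:P}, $\int_{B_1}|h-h_{B_1}|^2d\mu\le C$. On $\{u\le1\}\cap B_1$, a set of measure at least $\delta_1$, we have $\psi\le1/t\le k$ and so $h\le\log2k$. Therefore $\delta_1(h_{B_1}-\log2k)_+^2\le C$, and
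$$
\int_{B_1}(h-\log2k)_+^2\,d\mu\le C/\delta_1 .
$$
Where $\psi>\sqrt k$ we have $h-\log2k>\frac12\log(J/4)$. Hence
\begin{equation}\label{eq:big}
\mu\big(\{\psi>\sqrt k\}\cap B_1\big)\le\frac{C}{\delta_1\log^2(J/4)} .
\end{equation}

The second term transfers this information to $u$. On the set $\{u>t\}\cap\{\psi\le\sqrt k\}$ we have $\psi<1=\min\{u/t,1\}$, so $F=0$ there by Lemma \ref{lem:env}. On the same set $\psi+k\le2\sqrt k$. Thus \eqref{eq:log} yields
\begin{equation}\label{eq:small}
\mu\big(\{u>t\}\cap\{\psi\le\sqrt k\}\cap B_1\big)\le C\sqrt k .
\end{equation}
Adding \eqref{eq:big} and \eqref{eq:small}, and recalling that $t\le J^J$, we find
$$
\mu\big(\{u>J^J\}\cap B_1\big)\le\frac{C}{\delta_1\log^2(J/4)}+\frac C{\sqrt J}.
$$
We choose $J$ so that the right-hand side is at most $\delta_2$, and take $H_0=J^J$.
\end{proof}

\section{Harnack inequality and its consequences}\label{sec:harnack}

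The two theorems of Section \ref{sec:measure} combine into a growth lemma.

\begin{lemma}\label{lem:growth}
Given $\delta\in(0,1)$, there is $H>1$, depending only on $\delta$ and universal constants, such that the following holds. If $u\ge0$ and $\Mm u\le f$ in $6B$, and $t>0$ satisfies $\inf_Bu\le t$ and $\|f\|_{6B}\le t$, then
$$
\mu\big(\{u>Ht\}\cap B\big)\le\delta\,\mu(B).
$$
\end{lemma}

\begin{proof}
Let $t'=C_1t$, with $C_1\ge3$ as in \eqref{eq:mono}. Then $\|f\|_{2B}\le t'$ and $\inf_Bu<t'/2$. By Theorem \ref{thm:density}, $\mu(\{u<t'\}\cap2B)>\delta_0\mu(2B)$. Now apply Theorem \ref{thm:expansion} to $u/t'$ and the ball $2B$, with $\delta_1=\delta_0$ and $\delta_2=\delta/(2^\nu D)$. The lemma holds with $H=C_1H_0$.
\end{proof}

Since $\delta$ is arbitrary, Vitali's covering lemma is enough to iterate this estimate.

\begin{lemma}\label{lem:weak}
There is a universal $\varepsilon\in(0,1)$ such that, if $u\ge0$ and $\Mm u\le f$ in $61B$, then
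$$
\Big(\fint_Bu^\varepsilon d\mu\Big)^{1/\varepsilon}\le C\Big(\inf_Bu+\|f\|_{61B}\Big).
$$
\end{lemma}

\begin{proof}
Let $B=B_r(x)$. We first note that
\begin{equation}\label{eq:cork}
\mu(B_{5s}(y))\le12^\nu D\,\mu(B_s(y)\cap B)\qquad\text{for }y\in B,\ 0<s\le2r .
\end{equation}
To see this, let $z$ be the point at distance $\min\{s/2,d(x,y)\}$ from $y$ on a minimising geodesic from $y$ to $x$. Then $B_{s/2}(z)\subset B_s(y)\cap B$ and $B_{5s}(y)\subset B_{6s}(z)$, so \eqref{eq:V} applies.

Let $H$ be given by Lemma \ref{lem:growth} for $\delta=(2\cdot12^\nu D)^{-1}$. Fix any $t>\inf_Bu+C_1\|f\|_{61B}$ and define
$$
E_m=\{u>H^mt\}\cap B,\qquad m\ge0.
$$
These are open proper subsets of $B$. Fix $m$. For $y\in E_{m+1}$, let $s(y)\in(0,2r)$ be the distance from $y$ to $B\setminus E_m$. By Vitali's lemma we can select, among the balls $B_{s(y)}(y)$, a countable disjoint family $\{B^i\}$ such that the balls $5B^i$ cover $E_{m+1}$.

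By construction, $B^i\cap B\subset E_m$ and $\inf_{5B^i}u\le H^mt$. Also $30B^i\subset61B$, so $\|f\|_{30B^i}\le t\le H^mt$ by \eqref{eq:mono}. Lemma \ref{lem:growth} in the balls $5B^i$, followed by \eqref{eq:cork}, gives
$$
\mu(E_{m+1})\le\delta\sum_i\mu(5B^i)\le\frac12\sum_i\mu(B^i\cap B)\le\frac12\,\mu(E_m).
$$
Hence $\mu(E_m)\le2^{-m}\mu(B)$. Choosing $\varepsilon\in(0,1)$ with $H^\varepsilon\le\sqrt2$, we get
$$
\fint_Bu^\varepsilon d\mu\le t^\varepsilon+\sum_{m\ge0}2^{-m}(H^{m+1}t)^\varepsilon\le Ct^\varepsilon .
$$
It remains to let $t$ decrease to $\inf_Bu+C_1\|f\|_{61B}$.
\end{proof}

For subsolutions, Theorem \ref{thm:density} alone gives a local maximum principle.

\begin{lemma}\label{lem:max}
Let $\varepsilon$ be as in Lemma \ref{lem:weak}. If $\Mp v\ge-f$ in $2B$, then
$$
\sup_Bv\le C\Big[\Big(\fint_{2B}v_+^\varepsilon\,d\mu\Big)^{1/\varepsilon}+\|f\|_{2B}\Big].
$$
\end{lemma}

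\begin{proof}
Denote the expression in square brackets by $Q$. Let $B=B_r(x)$, and assume that $\sup_Bv>0$. Put $\beta=\nu/\varepsilon$ and $\zeta(y)=\frac32r-d(x,y)$. Let $y_0$ be a maximum point of $\zeta^\beta v$ on the compact set $\{\zeta\ge0\}$. Then $m=v(y_0)$ and $\zeta_0=\zeta(y_0)$ are positive.

Define $\tau\in(0,1)$ by $(1-\tau)^{-\beta}=\frac98$, and let $B'=B_{\tau\zeta_0/2}(y_0)$. In $2B'$ we have $\zeta\ge(1-\tau)\zeta_0$, and hence $v\le\frac98m$. So $u=\frac98m-v$ is nonnegative in $2B'$, and it satisfies $\Mm u\le f$ and $u(y_0)=m/8$. The conclusion of Theorem \ref{thm:density} with $t=m/2$ therefore fails in $B'$, and one of its two hypotheses must fail. In view of \eqref{eq:mono}, either
$$
m/2<\|f\|_{2B'}\le C_1\|f\|_{2B},
$$
or
$$
\mu\big(\{v>\tfrac58m\}\cap2B'\big)>\delta_0\,\mu(2B')\ge c\,(\zeta_0/r)^\nu\mu(2B).
$$
Since $\zeta_0\le\frac32r$, both cases give $(\zeta_0/r)^\beta m\le CQ$. Finally, $\zeta\ge r/2$ in $B$, so $\sup_Bv\le2^\beta(\zeta_0/r)^\beta m$.
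\end{proof}

We now drop the smoothness conventions of Section \ref{sec:measure}. Since $p>n$, functions in $W^{2,p}_{\rm loc}$ are continuous. For such functions, the differential inequalities are understood almost everywhere.

\begin{theorem}[Harnack inequality]\label{thm:harnack}
Let $(M,\omega)$ be a complete K\"ahler manifold satisfying $(H)$. Let $p>\nu/2$ and $0<R\le R_0/4$. Suppose that $u\in W^{2,p}_{\rm loc}(B_{2R})$ is nonnegative and that $\Mm u\le f$ in $B_{2R}$, where $0\le f\in L^p(B_{2R})$. Then
\begin{equation}\label{eq:weakH}
\Big(\fint_{B_R}u^\varepsilon d\mu\Big)^{1/\varepsilon}\le C\Big(\inf_{B_R}u+\|f\|_{B_{2R}}\Big).
\end{equation}
If moreover $\Mp u\ge-f$ in $B_{2R}$, then
\begin{equation}\label{eq:H}
\sup_{B_R}u\le C\Big(\inf_{B_R}u+\|f\|_{B_{2R}}\Big).
\end{equation}
The constants $\varepsilon>0$ and $C$ depend only on $n,\lambda,\Lambda,p,\nu$ and $D$.
\end{theorem}

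\begin{proof}
Suppose first that $u$ is $C^2$ and $f$ is continuous, and that the hypotheses hold in $B_{3R/2}$. We prove the estimates with $\Phi=\|f\|_{B_{3R/2}}$ in place of $\|f\|_{B_{2R}}$. Let $r=10^{-4}R$ and
$$
I(y)=\Big(\fint_{B_r(y)}u^\varepsilon d\mu\Big)^{1/\varepsilon},\qquad y\in B_R.
$$
By Lemma \ref{lem:weak} and \eqref{eq:mono},
\begin{equation}\label{eq:I}
I(y)\le C\Big(\inf_{B_r(y)}u+\Phi\Big).
\end{equation}
Let $y,y'\in B_R$ with $d(y,y')\le r/2$. Then $B_{r/2}(y)\subset B_r(y')$, and so
$$
\inf_{B_r(y')}u\le\inf_{B_{r/2}(y)}u\le CI(y).
$$
Thus $I(y')\le C(I(y)+\Phi)$. Any two points of $B_R$ are joined, through the centre, by a path in $B_R$ of length less than $2R$. A bounded number of such steps, together with \eqref{eq:I}, therefore gives
$$
I(y)\le C\Big(\inf_{B_R}u+\Phi\Big)\qquad\text{for every }y\in B_R .
$$
By \eqref{eq:V}, $B_R$ is covered by a universally bounded number of balls $B_r(y)$ with $y\in B_R$, each of measure at most $C\mu(B_R)$. This proves \eqref{eq:weakH}. If also $\Mp u\ge-f$, Lemma \ref{lem:max} with $B=B_{r/2}(y)$ gives $u(y)\le C(I(y)+\Phi)$, and \eqref{eq:H} follows.

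In general, take smooth functions $u_m$ that converge to $u$, in $W^{2,p}$ and uniformly, on a neighbourhood of $\overline B_{3R/2}$. After adding constants that tend to zero, we may assume $u_m\ge0$ there. Put $f_m=(\Mm u_m)_+$ for the first statement, and $f_m=\max\{(\Mm u_m)_+,(\Mp u_m)_-\}$ for the second. Then $f_m$ is continuous and $f_m\le f+C|dd^c(u_m-u)|$ almost everywhere. We apply the first part to $u_m$ and $f_m$, let $m\to\infty$, and use $\|f\|_{B_{3R/2}}\le C_1\|f\|_{B_{2R}}$.
\end{proof}

The result announced in the introduction is a special case.

\begin{theorem}[Ricci lower bound]\label{thm:ricci}
Let $(M,\omega)$ be a complete K\"ahler manifold of complex dimension $n$ with $\Ric\ge-\kappa$, $\kappa\ge0$. Let $n<p<\infty$ and $R>0$, and let $L$ be as in \eqref{eq:L}--\eqref{eq:ell}. Then every nonnegative $u\in W^{2,p}_{\rm loc}(B_{2R})$ satisfies
$$
\sup_{B_R}u\le C\Big\{\inf_{B_R}u+R^2\Big(\fint_{B_{2R}}|Lu|^p\,d\mu\Big)^{1/p}\Big\},
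$$
where $C$ depends only on $n,p,\lambda,\Lambda$ and $\kappa R^2$.
\end{theorem}

\begin{proof}
Take $\nu=n+p$, so that $2n<\nu<2p$. By Remark \ref{rem:ricci}, $(H)$ holds with $R_0=4R$ and $D=D(n,\kappa R^2)$. We may assume that $f=|Lu|$ belongs to $L^p(B_{2R})$, and Theorem \ref{thm:harnack} applies.
\end{proof}

Applied on small balls, the Harnack inequality gives H\"older continuity.

\begin{theorem}[$C^\alpha$ estimates]\label{thm:holder}
Assume $(H)$, $p>\nu/2$ and $0<R\le R_0/4$. Let $u\in W^{2,p}_{\rm loc}(B_{2R})$ be bounded, with $\Mm u\le f$ and $\Mp u\ge-f$ in $B_{2R}$. Then, for a universal $\alpha\in(0,1)$,
$$
|u(y)-u(z)|\le C\Big(\frac{d(y,z)}R\Big)^\alpha\Big(\osc_{B_{2R}}u+\|f\|_{B_{2R}}\Big),\qquad y,z\in B_R .
$$
\end{theorem}

\begin{proof}
Let $y\in B_R$ and $r\le R/2$. We apply \eqref{eq:H} in $B_{2r}(y)$ to $u-\inf_{B_{2r}(y)}u$ and to $\sup_{B_{2r}(y)}u-u$, and add the results. With \eqref{eq:mono}, this gives
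$$
\osc_{B_r(y)}u\le\vartheta\osc_{B_{2r}(y)}u+C(r/R)^{2-\nu/p}\|f\|_{B_{2R}}
$$
for a universal $\vartheta\in(0,1)$. Choose $\alpha\in(0,1)$ with $2^{-\alpha}>\vartheta$ and $\alpha<2-\nu/p$. Iteration over dyadic radii gives
$$
\osc_{B_r(y)}u\le C(r/R)^\alpha\Big(\osc_{B_{2R}}u+\|f\|_{B_{2R}}\Big),\qquad 0<r\le R.
$$
This proves the estimate when $d(y,z)<R$. Otherwise it is trivial.
\end{proof}

Applied on large balls, it extends Yau's Liouville theorem.

\begin{theorem}[Liouville theorem]\label{thm:liouville}
Let $(M,\omega)$ be a complete K\"ahler manifold. Suppose either that $\Ric\ge0$ and $p>n$, or, more generally, that $(H)$ holds with $R_0=\infty$ and $p>\nu/2$. Let $u\in W^{2,p}_{\rm loc}(M)$ satisfy $\Mm u\le0\le\Mp u$. If $u$ is bounded below, or if $\sup_{B_R(x)}|u|=o(R^\alpha)$ as $R\to\infty$ for some $x\in M$, then $u$ is constant.
\end{theorem}

\begin{proof}
In the first case, apply \eqref{eq:H} to $u-\inf_Mu$ in $B_{2R}(x)$, for a fixed $x$. In the second, apply Theorem \ref{thm:holder} to $u$ in $B_{2R}(x)$. Then let $R\to\infty$.
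\end{proof}

\begin{remark}
For $n\ge2$, Theorem \ref{thm:ricci} fails with $p=n$, even for the Laplacian of $\mathbb C^n$. For $0<\tau<\frac1{10}$, the functions $u_\tau=\log\log\big(1/(|z|^2+\tau)\big)$ are smooth and positive in $B_{1/2}$, and
$$
|\Delta u_\tau|\le\frac{C}{|z|^2\log(1/|z|^2)}\in L^n(B_{1/2}).
$$
As $\tau\to0$, their infima over $B_{1/4}$ stay bounded, while $u_\tau(0)\to\infty$.
\end{remark}

\begin{remark}
Condition $(H)$ with $R_0=\infty$ is stable under uniform equivalence of metrics, with a new constant $D$; see \cite[Chapter 5]{SC2}. Theorems \ref{thm:harnack}, \ref{thm:holder} and \ref{thm:liouville} therefore hold at all scales whenever the K\"ahler metric is uniformly equivalent to a complete Riemannian metric with $\Ric\ge0$, whatever its own curvature. They then apply to the Chern Laplacian of every Hermitian metric uniformly equivalent to $\omega$, with no assumption on its torsion.
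\end{remark}

\end{document}
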